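\documentclass[10pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\V{\mathcal{V}}
\def\Lie{\mathcal{L}}
\def\D{\mathcal{D}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title[Compact null hypersurfaces]{On symmetries and dynamics of compact null hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Isenberg and Moncrief conjectured that a compact null hypersurface of a vacuum or electrovacuum spacetime is a Killing horizon. We decide this question for analytic metrics. In vacuum in any dimension, and in electrovacuum in dimension four, the conclusion holds exactly when the hypersurface is totally geodesic, with no assumption on the surface gravity or on the generators. It fails for a compact null hypersurface of Taub--NUT space, and for a totally geodesic one in six-dimensional electrovacuum. For smooth metrics, we obtain the symmetry to infinite order.
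\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The presence of a compact hypersurface puts no constraint on a Riemannian metric. The situation is different for a compact null hypersurface of a spacetime. It is ruled by null geodesics, its generators. Along them the Einstein equations become transport equations, and compactness allows only bounded solutions. Isenberg and Moncrief expected the outcome to be always a symmetry of the spacetime. We show here that, for analytic metrics, this is governed by two conditions. The hypersurface must be totally geodesic, and its generators must be the orbits of an equicontinuous flow. In vacuum, the second condition follows from the first.

Our work extends the theorem of Moncrief and Isenberg on closed generators \cite{MI83}, and supplies the degenerate case left out by \cite{BR,GM,PR}. The approach comes from the study by Mehidi and Zeghib \cite{MZ} of the parallel flow of a compact Brinkmann spacetime.

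\subsection{Killing horizons}
A spacetime is a connected, time-oriented, smooth Lorentzian manifold $(M,g)$ of dimension $n+1\geq 3$. It is \emph{electrovacuum} if it carries a $2$-form $F$ such that
\begin{equation}\label{EM}
\Ric=\lambda g+2\,F\circ F-\frac{|F|^2}{n-1}\,g,\qquad dF=0,\qquad \dv F=0 .
\end{equation}
Here $(F\circ F)_{ab}=F_{ac}F_b{}^c$, $|F|^2=F_{ab}F^{ab}$, and $\lambda\in\R$ is a positive multiple of the cosmological constant. The vacuum case is $F=0$, $\lambda=0$.

Throughout, $H\subset M$ is a smooth embedded null hypersurface which is compact, connected and without boundary. Its generators form a foliation $\V$ of dimension one.

\begin{definition}
(1) A \emph{generator field} is a future directed null vector field $V$ on $H$, tangent to $H$. Its \emph{surface gravity} is the function $\kappa_V$ defined by $\nabla_VV=\kappa_VV$.

(2) $H$ is a \emph{Killing horizon} if some generator field extends to a Killing field on a neighborhood of $H$.
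\end{definition}

The conjecture of \cite{MI83}, as recorded in the introduction of \cite{GM}, is that every compact null hypersurface of an (electro)vacuum spacetime is a Killing horizon.

\subsubsection{Earlier results}
They assume either that the generators are closed or that they are incomplete, or else that some symmetry is given in advance.

\subsubsection*{Closed generators}
For analytic metrics, this case was settled by Moncrief and Isenberg, first in dimension four \cite{MI83,IM85} and later in higher dimension \cite{MI08}. Friedrich, R\'acz and Wald \cite{FRW} treated smooth metrics when the surface gravity is non-zero.

\subsubsection*{Non-degenerate case}
A totally geodesic $H$ is called non-degenerate if it has an incomplete generator. Bustamante and Reiris \cite{BR}, and Gurriaran and Minguzzi \cite{GM}, proved that some generator field then has constant non-zero surface gravity; see \cite{MI20} for an earlier analytic result. In vacuum, Petersen and R\'acz \cite{PR} and Petersen \cite{Pet} extended this field to a Killing field, for smooth metrics.

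\subsubsection*{Degenerate case}
Here all generators are complete. Examples are obtained from quotients of plane waves and of the extremal Kerr horizon. Hounnonkpe and Minguzzi \cite{HM} proved that there is a generator field with zero surface gravity. For stationary analytic black holes, Hollands and Ishibashi \cite{HI} obtained a Killing field under a Diophantine condition on the angular velocities. Recent work on degenerate horizons, such as \cite{DL,HLZ,KS}, concerns products of a line with a compact cross-section. We know of no earlier symmetry theorem for a general degenerate $H$. Such an $H$ need not have a cross-section, and no ambient Killing field is available to control its generators.

\subsubsection{The general case}
Our main result is the following.

\begin{theorem}\label{main}
Let $(M,g,F)$ be an analytic electrovacuum spacetime with $\lambda\geq0$. Assume that $F=0$ or that $\dim M\leq4$. Then a compact null hypersurface $H$ is a Killing horizon if and only if it is totally geodesic. In this case the Killing field can be chosen to preserve $F$.
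\end{theorem}

We add two comments.

\subsubsection*{Total geodesy}
It is automatic for Cauchy horizons \cite{Lar,Min}. It is also automatic if all generators are complete in the same time direction. Indeed, the Raychaudhuri equation then gives a sign to the expansion. The expansion is a divergence on $H$, so it vanishes, and then so does the shear. Thus Theorem \ref{main} applies to every $H$ with complete generators.

\subsubsection*{Smooth metrics}
Analyticity is used only at the last step, to integrate a formal Killing field. We do not decide whether this step can be carried out for a smooth metric near a degenerate $H$.

\subsection{Reduction to a dynamical condition}
A vector field on $H$ is \emph{equicontinuous} if it preserves a Riemannian metric. Its flow then lies in a compact group of diffeomorphisms. The foliation $\V$ is \emph{isometric} if some generator field is equicontinuous. The next theorem holds in every dimension and for every $\lambda$.

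\begin{theorem}\label{reduction}
Let $H$ be a compact null hypersurface of an electrovacuum spacetime $(M,g,F)$.
\begin{enumerate}
\item If $H$ is totally geodesic and $\V$ is isometric, then some generator field extends to a vector field $K$ near $H$ such that $\Lie_Kg$ and $\Lie_KF$ vanish to infinite order along $H$.
\item If $g$ and $F$ are analytic, then $H$ is a Killing horizon if and only if $H$ is totally geodesic and $\V$ is isometric. The Killing field can then be chosen to preserve $F$.
\end{enumerate}
\end{theorem}

\subsection{Dynamics}
Both theorems rest on a statement about the intrinsic geometry of $H$. Write $\Ric_{|H}$ for the restriction to $TH$ of the Ricci tensor of $g$. A covariant tensor on $H$ is \emph{basic} if it is locally pulled back from the leaf space of $\V$.

\begin{theorem}\label{dynamics}
Let $H$ be a compact totally geodesic null hypersurface of a smooth spacetime, and assume that $\Ric_{|H}$ is basic.
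\begin{enumerate}
\item If $\Ric_{|H}\geq0$, then $\V$ is isometric.
\item If $\V$ is isometric, then there is a generator field which is equicontinuous and has constant surface gravity.
\item If $H$ is a Killing horizon, then $\V$ is isometric.
\end{enumerate}
\end{theorem}

\subsubsection*{The parametrization problem}
Item (2) is not a formal consequence of \cite{HM}. A geodesic generator field is unique up to a factor constant along the generators, so its parametrization is imposed. On the other hand, a smooth time change of a linear flow on a torus can be weakly mixing \cite{Fay}. This is a small divisor problem, of the kind that leads to the Diophantine condition in \cite{HI}.

\subsubsection*{The method}
The same difficulty appears in \cite[Sections 8 and 9]{MZ}. There, the null foliation of a compact totally geodesic null leaf is transversally Riemannian, so its leaf closures are tori by Carri\`ere's theorem \cite{Car}. This says nothing about the parametrized flow. Mehidi and Zeghib obtain its equicontinuity by enclosing the foliation in a torus action and using the extra rigidity of the connection. We follow this scheme. Their torus is built from the local Killing fields of a locally homogeneous core, which we do not have. Ours comes from Dom\'inguez's tenseness theorem, and lives at first on an abelian cover of $H$. The field equations replace the parallelism of the vector field. They give a linear elliptic equation for the time change, which removes the small divisors.

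\subsection{Counterexamples}
The hypotheses of Theorem \ref{main} cannot be dropped.

\begin{theorem}\label{examples}
\begin{enumerate}
\item Taub--NUT space, which is an analytic vacuum spacetime of dimension $4$, contains an analytic null hypersurface diffeomorphic to $\mathbb S^3$ which is not totally geodesic. In particular it is not a Killing horizon.
\item There is an analytic spacetime of dimension $4$, with $F=0$ and $\lambda<0$, containing a compact totally geodesic null hypersurface no connected neighborhood of which has a non-zero Killing field.
\item The same holds for an analytic electrovacuum spacetime of dimension $6$ with $\lambda=0$.
\end{enumerate}
\end{theorem}

The spacetime in (1) does have Killing fields, but none of them is everywhere tangent to the generators. We do not know whether an example like (3) exists in dimension $5$.

\subsection{Organization of the article}
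Section \ref{geometry} collects the local identities. The torus action is constructed in Section \ref{torus}. In Section \ref{average} we average the connection of $H$ over this torus. Section \ref{proofdyn} proves Theorem \ref{dynamics}, and Section \ref{extension} proves Theorems \ref{reduction} and \ref{main}. The counterexamples are in Section \ref{counter}.

\section{Geometry of a totally geodesic null hypersurface}\label{geometry}

From here to the end of Section \ref{average}, $H$ is totally geodesic. Our conventions are $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and $\Ric(X,Y)=\tr(Z\mapsto R(Z,X)Y)$.

\subsection{Transverse Riemannian structure}
Let $h$ be the degenerate metric induced on $H$. The Levi-Civita connection induces a torsion free connection $\nabla$ on $H$, which preserves $h$ and hence its kernel. So each generator field $V$ has a $1$-form $\omega_V$ such that
\[
\nabla_XV=\omega_V(X)V,\qquad \kappa_V=\omega_V(V),\qquad \omega_{\rho V}=\omega_V+d\log\rho\quad(\rho>0).
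\]
It follows that $\Lie_Vh=0$. Thus $h$ is basic and $\V$ is transversally Riemannian.

A covariant tensor $S$ on $H$ is \emph{semi-basic} if it vanishes as soon as one argument is $V$. It is basic if and only if it is semi-basic and $\Lie_VS=0$. The metric $h$ defines a scalar product $\langle\cdot,\cdot\rangle$ on semi-basic tensors, which is preserved by the flow of every generator field.

By the Koszul formula, $\nabla$ projects to the Levi-Civita connection of the local leaf spaces. In particular, $\nabla S$ is basic when $S$ is, and the curvature of $\nabla$ projects to that of $h$. We write $\Ric_h$ and $\dv_h$ for the Ricci tensor and the divergence of the local leaf spaces, pulled back to $H$.

\begin{fact}\label{equi}
A generator field $V$ is equicontinuous if and only if there is a $1$-form $\theta$ on $H$ with $\theta(V)=1$ and $i_Vd\theta=0$.
\end{fact}

\begin{proof}
If $V$ preserves a Riemannian metric $\sigma$, take $\theta=\sigma(V,\cdot)/\sigma(V,V)$. Conversely, such a form $\theta$ is $V$-invariant, so $V$ preserves $h+\theta\otimes\theta$.
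\end{proof}

\subsection{Variation of the connection}
The next identities are familiar from the theory of isolated horizons; see \cite{ABL,GM}.

\begin{fact}\label{identities}
Let $V$ be a generator field and $\omega=\omega_V$. For $X,Y$ tangent to $H$,
\[
\Ric(V,X)=d\omega(V,X),\qquad (\Lie_V\nabla)(X,Y)=N_V(X,Y)\,V,
\]
where
\begin{equation}\label{NV}
N_V=\Sym\nabla\omega+\omega\otimes\omega+\tfrac12\bigl(\Ric_{|H}-\Ric_h\bigr).
\end{equation}
Moreover, for every positive function $\rho$,
\begin{equation}\label{rescale}
\rho\,N_{\rho V}=\nabla d\rho+\omega\otimes d\rho+d\rho\otimes\omega+\rho\,N_V .
\end{equation}
\end{fact}

\begin{proof}
We have $R(X,Y)V=d\omega(X,Y)V$. Since the curvature projects to the leaf space, $R(V,X)Y=\mu(X,Y)V$ for some bilinear form $\mu$. Choose a null vector $Z$ with $g(Z,V)=1$, and an orthonormal basis $(e_i)$ of $\{V,Z\}^\perp$. Then
\begin{align*}
\Ric(X,Y)&=\sum_i g(R(e_i,X)Y,e_i)+g(R(V,X)Y,Z)+g(R(Z,X)Y,V)\\
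&=\Ric_h(X,Y)+\mu(X,Y)+\mu(Y,X).
\end{align*}
Taking $Y=V$ gives the first identity, because $\mu(V,X)=0$ and $\mu(X,V)=d\omega(V,X)$. Next,
\[
(\Lie_V\nabla)(X,Y)=\nabla^2_{X,Y}V+R(V,X)Y=(\nabla\omega+\omega\otimes\omega+\mu)(X,Y)\,V.
\]
The left side is symmetric in $X,Y$, and symmetrizing gives \eqref{NV}. To get \eqref{rescale}, replace $\omega$ by $\omega+d\log\rho$ in \eqref{NV}.
\end{proof}

Suppose that $\Ric_{|H}$ is basic. Then, for every generator field,
\begin{equation}\label{closed}
i_Vd\omega_V=0,\qquad\text{hence}\qquad \Lie_V\omega_V=d\kappa_V .
\end{equation}
In particular, if $\kappa_V$ is a non-zero constant, then $V$ is equicontinuous: apply Fact \ref{equi} to $\omega_V/\kappa_V$.

\subsection{The electrovacuum case}

\begin{fact}\label{maxwell}
Assume \eqref{EM}. Then the restriction $f$ of $F$ to $H$ is basic, and $F(V,\cdot)=E\,g(V,\cdot)$ along $H$ for a basic function $E$. The tensor $\Ric_{|H}$ is basic. It is non-negative if $\lambda\geq0$ and either $F=0$ or $\dim M\leq4$.
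\end{fact}

\begin{proof}
By Fact \ref{identities}, $\Ric(V,V)=0$, so the covector $F(V,\cdot)$ has zero square. It also vanishes on $V$, so it is a multiple $E\,g(V,\cdot)$. Thus $f$ is semi-basic and closed, hence basic. In the frame used above,
\[
0=(\dv F)(V)=\sum_i(\nabla_{e_i}f)(e_i,V)+(\nabla_VF)(Z,V).
\]
The sum vanishes because $\nabla f$ is basic. Differentiating $F(V,\cdot)=E\,g(V,\cdot)$ along $V$ shows that the last term is $-V(E)$. So $E$ is basic. Finally, $F\circ F$ restricts to $f\circ f$, and $|F|^2=|f|^2-2E^2$. Therefore
\[
\Ric_{|H}=\lambda h+2f\circ f+\frac{2E^2-|f|^2}{n-1}\,h,
\]
which is basic. If $n=2$, then $f=0$. If $n=3$, then $f\circ f=\frac12|f|^2h$. The last claim follows.
\end{proof}

\section{The torus hull of the null foliation}\label{torus}

\subsection{Tenseness}
We use the following theorem of Dom\'inguez \cite{Dom}. A simpler proof for foliations of dimension one is given in \cite{NR}.

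\begin{theorem}[Dom\'inguez]\label{tense}
For every Riemannian foliation of a closed manifold, there is a bundle-like metric for which the mean curvature form of the leaves is basic.
\end{theorem}

Take such a metric for $\V$. Let $\xi$ be the unit generator field and $\theta$ its dual form. Up to sign, the mean curvature form is $i_\xi d\theta$. So
\begin{equation}\label{pair}
\theta(\xi)=1,\qquad \alpha:=i_\xi d\theta=\Lie_\xi\theta\ \text{ is basic}.
\end{equation}
We fix a pair $(\xi,\theta)$ satisfying \eqref{pair}. When $\V$ is isometric, \emph{we choose it with $\alpha=0$}, using Fact \ref{equi}. We endow $H$ with the Riemannian metric $\sigma=h+\theta\otimes\theta$.

The form $\alpha$ is closed; its class is the \'Alvarez class of $\V$ \cite{AL}. Let us recall the argument. The form $\Omega=d\theta-\theta\wedge\alpha$ is semi-basic, and $\Lie_\xi\Omega=d\alpha$ is basic. So the flow of $\xi$ at time $t$ pulls $\Omega$ back to $\Omega+t\,d\alpha$. This flow preserves the norm of semi-basic forms, hence $d\alpha=0$.

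\begin{fact}\label{divergence}
For a basic $1$-form $\nu$, we have $\dv_\sigma\nu=\dv_h\nu-\langle\alpha,\nu\rangle$. Consequently, if $\dv_h\nu=0$ and $u$ is a basic function on $H$, then
\begin{equation}\label{integral}
\int_He^{-u}\,\langle\alpha+du,\nu\rangle\,d\mathrm{vol}_\sigma=0 .
\end{equation}
\end{fact}

\begin{proof}
The $\sigma$-dual $Y$ of $\nu$ is projectable and satisfies $\theta(Y)=0$. Locally, the volume form of $\sigma$ is $\theta\wedge\mathrm{vol}_h$. We have $\Lie_Y\mathrm{vol}_h=(\dv_h\nu)\mathrm{vol}_h$ and $(\Lie_Y\theta)(\xi)=-\alpha(Y)$. This gives the first formula. For the second, integrate $\dv_\sigma(e^{-u}\nu)$ over $H$.
\end{proof}

\subsection{A torus action on an abelian cover}
Let $\widetilde H\to H$ be the covering associated with the kernel of the period homomorphism of $\alpha$, and let $\Gamma$ be its deck group. Objects lifted to $\widetilde H$ keep their names. On $\widetilde H$ we have $\alpha=da$, where $a$ is basic, and
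\[
a\circ\gamma=a+\chi(\gamma)\qquad(\gamma\in\Gamma)
\]
for an injective homomorphism $\chi:\Gamma\to\R$. In particular $\Gamma$ is abelian. If $\alpha=0$, we take $a=0$. Set
\[
W=e^{-a}\xi .
\]
Then $\Lie_W\theta=e^{-a}\alpha+d(e^{-a})=0$. So $W$ is a Killing field of the complete Riemannian manifold $(\widetilde H,\sigma)$. It has a complete flow $\phi_t$, and $\gamma^*W=e^{-\chi(\gamma)}W$. If $\alpha$ is exact, then $\widetilde H=H$ and $W$ is an equicontinuous generator field. Thus $\V$ is isometric if and only if $\alpha$ is exact.

\begin{proposition}\label{hull}
The closure $T$ of $\{\phi_t\}$ in $\Iso(\widetilde H,\sigma)$ is a compact torus, normalized by $\Gamma$.
\end{proposition}

\begin{proof}
The group $\Gamma$ normalizes $\{\phi_t\}$, hence $T$. Let $G$ be the closure of $\Gamma T$ in the Lie group $\Iso(\widetilde H,\sigma)$. The group $G$ acts properly on $\widetilde H$, and $\Gamma$ acts cocompactly. So $\Gamma$ is a cocompact lattice of $G$, and $G$ is unimodular. The subgroup $T$ is normal in $G$. The quotient $G/T$ is abelian, because the image of $\Gamma$ is dense in it.

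A one-parameter subgroup of a Lie group either has compact closure, or is closed and isomorphic to $\R$. Suppose that the second case occurs. For $\gamma\in\Gamma$, the map $\Ad_\gamma$ acts by $e^{\pm\chi(\gamma)}$ on the Lie algebra of $T$, and trivially on that of $G/T$. Unimodularity gives $\chi=0$. Then $\widetilde H=H$ is compact, and so is its isometry group, which is a contradiction. So $T$ is compact, connected and abelian.
\end{proof}

\subsection{Averaging}
For a tensor or a connection $S$ on $\widetilde H$, let $\overline S$ be its average under $T$. We will use the following properties.
\begin{itemize}
\item Averaging commutes with $d$, and with every $T$-invariant linear differential operator.
\item It commutes with $\Gamma$, since conjugation by $\gamma$ preserves the Haar measure of $T$. So it acts on tensors of $H$.
\item $\overline{\Lie_WS}=0$, and $S$ is $T$-invariant if and only if $\Lie_WS=0$. In particular, $\sigma$ and all basic tensors are $T$-invariant.
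\end{itemize}

\section{The averaged equation}\label{average}

In this section and the next, $\Ric_{|H}$ is assumed to be basic. We use the term generator field on $\widetilde H$ as well.

\subsection{Surface gravity}
The results of this paragraph recover the existence of a generator field with constant surface gravity, which is due to \cite{BR,GM,HM}. We need it in a form adapted to $T$.

\begin{fact}\label{invariantform}
There is a function $\varphi$ on $H$ such that, for $V=e^{-\varphi}W$, the form $\omega_V$ is $T$-invariant and descends to $H$. The function $k=\omega_V(W)$ is constant.
\end{fact}

\begin{proof}
The form $\omega_W=\omega_\xi-\alpha$ descends to $H$. By \eqref{closed}, $d\omega_W$ is basic, hence $T$-invariant. So $\omega_W-\overline{\omega_W}$ is closed. Since $T$ is connected, this form has the same periods on $\widetilde H$ as its average, which is zero. Thus $\omega_W-\overline{\omega_W}=d\varphi$ on $\widetilde H$.

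The function $\overline\varphi$ is constant, and we normalize it to be $0$. This determines $\varphi$, which is therefore $\Gamma$-invariant. Now $\omega_V=\overline{\omega_W}$. Finally, $0=\Lie_W\omega_V=i_Wd\omega_V+dk=dk$.
\end{proof}

\begin{fact}\label{nondeg}
If $k\neq0$, then $H$ has an equicontinuous generator field with surface gravity $k$.
\end{fact}

\begin{proof}
Applying $\gamma\in\Gamma$ to $k=\omega_V(W)$ gives $k=e^{-\chi(\gamma)}k$. So $\widetilde H=H$. Set
\[
w=\int_0^\infty e^{-s}\,e^{\varphi}\circ\phi_{-s/k}\,ds .
\]
This function is positive. It is smooth because the maps $\phi_t$ lie in the compact group $T$. An integration by parts gives $W(w)+kw=ke^\varphi$. So $K=wV$ has surface gravity $e^{-\varphi}(W(w)+kw)=k$. It is equicontinuous by the remark following \eqref{closed}.
\end{proof}

\subsection{The degenerate case}\label{degenerate}
Assume now that $k=0$. Then $\omega_V$ is semi-basic and $T$-invariant, hence basic. This remains true if we multiply $V$ by the basic function $\overline{e^\varphi}$. After doing so, we have
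\begin{equation}\label{norm}
W=\rho V,\qquad \overline\rho=1,\qquad \omega:=\omega_V\ \text{ is basic},
\end{equation}
where $\rho>0$ and $\omega$ both descend to $H$. In particular $\kappa_V=0$. The function $\rho$ is the time change between the isometric parametrization of $\V$ and the geodesic one.

Let $\nabla^0=\overline\nabla$. This is a $T$-invariant connection on $\widetilde H$. By Fact \ref{identities},
\[
\phi_t^*\nabla-\nabla=\Bigl(\int_0^t\phi_s^*N_W\,ds\Bigr)\otimes W .
\]
So this difference takes its values in $\R W$. By continuity the same is true for every element of $T$, and then for the average. Hence
\[
\nabla=\nabla^0+B\otimes W
\]
for a smooth symmetric $2$-tensor $B$.

\begin{proposition}\label{key}
With the normalization \eqref{norm}, we have $N_V=0$, that is,
\begin{equation}\label{quasi}
\Ric_h=2\Sym\nabla\omega+2\,\omega\otimes\omega+\Ric_{|H}.
\end{equation}
Moreover,
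\begin{equation}\label{linear}
\nabla^0d\rho+\omega\otimes d\rho+d\rho\otimes\omega=\Lie_W(\rho B).
\end{equation}
\end{proposition}

\begin{proof}
Since $\nabla^0$ is $T$-invariant, $N_W=\Lie_WB$. Also $\nabla d\rho=\nabla^0d\rho-W(\rho)B$. Substituting these two formulas in \eqref{rescale}, we find
\[
\Lie_W(\rho B)=\nabla^0d\rho+\omega\otimes d\rho+d\rho\otimes\omega+\rho N_V .
\]
By \eqref{NV}, the tensor $N_V$ is basic. So the right side is a $T$-invariant linear operator applied to $\rho$. Averaging, and using $\overline\rho=1$, we get $0=N_V$. Then \eqref{linear} follows.
\end{proof}

Equation \eqref{quasi} is the usual equation of an extremal horizon. Here it holds on the local leaf spaces of $\V$.

\section{Proof of Theorem \ref{dynamics}}\label{proofdyn}

We will use the following standard fact twice.

\begin{fact}\label{fredholm}
Let $\D=\Delta_\sigma+Y$, where $Y$ is a vector field on $H$. Then every function $u$ with $\D u\geq0$ is constant, and $C^\infty(H)=\D(C^\infty(H))\oplus\R$.
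\end{fact}

\begin{proof}
The first claim is the strong maximum principle. It shows that $\ker\D=\R$ and that $1$ is not in the image of $\D$. Since $\D$ is elliptic of index zero, the second claim follows.
\end{proof}

If $H$ is as in Fact \ref{nondeg}, all three conclusions of Theorem \ref{dynamics} hold. So we assume $k=0$, and we use the notation of Par.~\ref{degenerate}.

\subsection{The foliation is isometric}
We prove item (1) by a Bochner argument with drift. Related arguments appear in \cite{Heb} for Riemannian foliations and in \cite{KWW} for extremal horizons.

Consider on $H$ the operator
\[
\D_1u=\Delta_\sigma u+\sigma(\alpha+2\omega,du).
\]
It commutes with averaging. By Fact \ref{divergence}, for basic $u$ it equals $\dv_hdu+2\langle\omega,du\rangle$. By Fact \ref{fredholm}, there are a function $u$ and a constant $c$ such that
\[
\D_1u=c-\dv_h\alpha-2\langle\omega,\alpha\rangle .
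\]
The right side is basic, so we may replace $u$ by $\overline u$, which is basic. Then $\eta=\alpha+du$ is a closed basic form, and
\[
\dv_h\eta=c-2\langle\omega,\eta\rangle .
\]
Differentiating this equality in the direction of $\eta^\sharp$, and using that $\nabla\eta$ is symmetric, we get
\[
\langle\eta,d\dv_h\eta\rangle=-2(\nabla\omega)(\eta^\sharp,\eta^\sharp)-\langle\omega,d|\eta|^2\rangle .
\]
Bochner's formula on the local leaf spaces reads
\[
\tfrac12\dv_hd|\eta|^2=|\nabla\eta|^2+\langle\eta,d\dv_h\eta\rangle+\Ric_h(\eta^\sharp,\eta^\sharp).
\]
Combining the last two formulas with \eqref{quasi} gives
\[
\tfrac12\D_1|\eta|^2=|\nabla\eta|^2+2\langle\omega,\eta\rangle^2+\Ric_{|H}(\eta^\sharp,\eta^\sharp)\geq0 .
\]
So $|\eta|$ is constant, and then $\nabla\eta=0$. In particular $\dv_h\eta=0$. Formula \eqref{integral} with $\nu=\eta$ gives $\int_He^{-u}|\eta|^2\,d\mathrm{vol}_\sigma=0$. Thus $\alpha=-du$ is exact, and $\V$ is isometric. \qed

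\subsection{The geodesic parametrization is equicontinuous}
We prove item (2). Now $\alpha=0$, so $\widetilde H=H$, $W=\xi$, $\theta(W)=1$ and $i_Wd\theta=0$. Taking the $\sigma$-trace of \eqref{linear}, we get
\[
\D_2\rho=W(b),\qquad\text{where}\quad \D_2u=\tr_\sigma\nabla^0du+2\sigma(\omega,du),\quad b=\tr_\sigma(\rho B).
\]
The operator $\D_2$ has the form required in Fact \ref{fredholm}, and it commutes with $W$. Write $b=\D_2u+c$, with $c$ constant. Then
\[
\D_2\bigl(\rho-W(u)\bigr)=0 .
\]
So $\rho-W(u)$ is constant, and averaging shows that this constant is $1$. We have found a smooth solution of the cohomological equation
\[
\rho=1+W(u).
\]
The form $\theta'=\theta+du$ satisfies $\theta'(V)=(1+W(u))/\rho=1$ and $i_Vd\theta'=0$. By Fact \ref{equi}, the field $V$ is equicontinuous. Its surface gravity is zero. \qed

\subsection{The case of a Killing horizon}
We prove item (3). Let $K$ be a generator field which extends to a Killing field. Its flow preserves the connection of $H$, so $N_K=0$ and $\Lie_K\omega_K=0$. By \eqref{closed}, $\kappa_K$ is constant. If it is non-zero, then $K$ is equicontinuous and we are done.

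Otherwise, write $K=wV$ on $\widetilde H$, with $w>0$. Then $V(w)=\kappa_K=0$, so $w$ is basic. Since $K=we^{-a}\rho^{-1}\xi$, the basic function $u=\log w-a$ descends to $H$, and $\alpha+du=d\log w$. Since $N_K=N_V=0$, formula \eqref{rescale} gives
\begin{equation}\label{hessw}
\nabla dw=-\omega\otimes dw-dw\otimes\omega .
\end{equation}
Along any curve, this is a linear differential equation for $dw$. So $dw$ vanishes either everywhere or nowhere.

Suppose that it vanishes nowhere. The basic form $\nu=dw/|dw|$ descends to $H$. By \eqref{hessw},
\[
|dw|\,\dv_h\nu=\dv_hdw-(\nabla dw)(\nu^\sharp,\nu^\sharp)=0 .
\]
Then \eqref{integral} gives $\int_He^{-u}|d\log w|\,d\mathrm{vol}_\sigma=0$, a contradiction. So $dw=0$, the form $\alpha=-du$ is exact, and $\V$ is isometric. \qed

\section{Extension off the hypersurface, end of the proof of Theorem \ref{main}}\label{extension}

Assume \eqref{EM}, and that $H$ is totally geodesic with $\V$ isometric. By Fact \ref{maxwell} and Theorem \ref{dynamics}(2), there is an equicontinuous generator field $K$ with constant surface gravity $\kappa$. Write $\omega=\omega_K$. By \eqref{closed}, $\Lie_K\omega=0$. We now denote by $\theta$ a $1$-form with $\theta(K)=1$ and $i_Kd\theta=0$.

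The induction below follows the pattern of \cite{MI83,PR}. Equicontinuity takes the place of the periodicity used in \cite{MI83}, and of the condition $\kappa\neq0$ used in \cite{PR}.

\subsection{An adapted neighborhood}
Let $Z$ be the null vector field along $H$ such that $g(Z,X)=\theta(X)$ for all $X\in TH$. It is transverse to $H$. The map $(r,x)\mapsto\exp_x(rZ)$ identifies $]-\epsilon,\epsilon[\,\times H$ with a neighborhood of $H$. We extend all tensors of $H$, including $K$, independently of $r$.

Since $\partial_r$ is null and geodesic, the form $g(\partial_r,\cdot)$ is invariant under $\partial_r$, hence equal to $\theta$. So
\[
g=dr\otimes\theta+\theta\otimes dr+g_r,\qquad F=dr\wedge e_r+f_r,
\]
where $g_r$, $e_r$, $f_r$ are families of tensors on $H$, with $g_0=h$ and $f_0=f$. Set $A=\int_0^re_s\,ds$. The equation $dF=0$ gives $F=f+dA$. Define
\[
\pi=\Lie_Kg=\Lie_Kg_r,\qquad \beta=\Lie_KA .
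\]
Both tensors annihilate $\partial_r$, and $\Lie_KF=d\beta$. Let $g^{(j)}$ and $A^{(j)}$ be the coefficients of $r^j$ in the Taylor expansions of $g_r$ and $A$. We write $O(r^j)$ for the product of $r^j$ with a smooth tensor, and $\Box=\nabla^a\nabla_a$.

\begin{fact}\label{first}
Along $H$, we have $\nabla r=K$ and $\Box r=2\kappa$. Moreover,
\[
g^{(1)}(K,\cdot)=-2\omega,\qquad A^{(1)}(K)=-E,\qquad g(\nabla r,\nabla r)=2\kappa r+O(r^2).
\]
\end{fact}

\begin{proof}
The equality $\nabla r=K$ is clear from the form of $g$. The Hessian of $r$ vanishes on $TH\times TH$, since $H$ is totally geodesic. Hence $\Box r=2g(\nabla_KK,\partial_r)=2\kappa$.

For $X\in TH$, differentiating $g(K,\partial_r)=1$ gives $g(K,\nabla_X\partial_r)=-\omega(X)$. Since $d\theta(K,X)=0$, we also have $g(\nabla_K\partial_r,X)=-\omega(X)$. The sum of these two terms is $g^{(1)}(K,X)$.

Next, $A^{(1)}(K)=F(\partial_r,K)=-E$. Finally, the derivative of $g^{-1}(dr,dr)$ at $r=0$ is $-g^{(1)}(K,K)=2\kappa$.
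\end{proof}

\subsection{The formal Killing field}

\begin{lemma}\label{induction}
Let $j\geq1$. If $\pi$ and $\beta$ are $O(r^j)$, then they are $O(r^{j+1})$.
\end{lemma}

\begin{proof}
Write $\pi=r^jp+O(r^{j+1})$ and $\beta=r^jq+O(r^{j+1})$, where
\[
p=\Lie_Kg^{(j)},\qquad q=\Lie_KA^{(j)} .
\]
Set $\psi=d\beta=jr^{j-1}dr\wedge q+O(r^j)$. We apply $\Lie_K$ to the first and last equations in \eqref{EM}. Terms containing $\pi$ or $\beta$ without derivatives are $O(r^j)$. So, modulo $O(r^j)$,
\begin{multline}\label{linE}
-\Box\pi_{ab}+\nabla_a(\dv\pi)_b+\nabla_b(\dv\pi)_a-\nabla_a\nabla_b\tr\pi\\
=4\bigl(F_{ac}\psi_b{}^c+F_{bc}\psi_a{}^c\bigr)-\frac4{n-1}F^{cd}\psi_{cd}\,g_{ab},
\end{multline}
\begin{equation}\label{linM}
\Box\beta_b-\nabla_b\dv\beta=\bigl(\dv\pi-\tfrac12d\tr\pi\bigr)^cF_{cb}+F^{ac}\nabla_a\pi_{cb}.
\end{equation}
For any smooth tensor $S$, Fact \ref{first} gives
\begin{equation}\label{box}
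\Box(r^jS)=2j\,r^{j-1}\bigl(\nabla_KS+j\kappa S\bigr)+O(r^j).
\end{equation}
We also have
\begin{equation}\label{divs}
\dv\pi=jr^{j-1}p(K,\cdot)+O(r^j),\qquad \dv\beta=jr^{j-1}q(K)+O(r^j).
\end{equation}

\medskip
\noindent\underline{Step 1:} \emph{$p$ and $q$ are semi-basic.}
For $j=1$, this follows from Fact \ref{first}, because $\omega$ and $E$ are $K$-invariant. Let $j\geq2$. The terms $\Box\pi$ and $\Box\beta$, and the right sides of \eqref{linE} and \eqref{linM}, are $O(r^{j-1})$. Evaluate \eqref{linE} on $(\partial_r,X)$, with $X$ tangent to $H$. The coefficient of $r^{j-2}$ is $j(j-1)p(K,X)$, so $p(K,X)=0$. Evaluating \eqref{linM} on $\partial_r$ gives $q(K)=0$ in the same way.

\medskip
\noindent\underline{Step 2:} \emph{transport equations.}
Let $X,Y$ be vector fields on $H$. We evaluate \eqref{linE} on $(X,Y)$ and \eqref{linM} on $X$. We claim that all terms are $O(r^j)$, except possibly those containing $\Box$.

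By \eqref{divs} and Step 1, $\dv\pi$ and $\dv\beta$ are $O(r^j)$. So are their derivatives along $X$ and $Y$. We have $\tr\pi=O(r^j)$, and $dr(\nabla_XY)=O(r)$ because $H$ is totally geodesic. Hence $(\nabla d\tr\pi)(X,Y)=O(r^j)$.

It remains to look at the coefficients of $r^{j-1}$ on the right sides. Recall that $F(K,\cdot)=E\,g(K,\cdot)$ along $H$. In \eqref{linE}, the coefficient is a combination of
\[
q(Y)F(X,K),\qquad q(X)F(Y,K),\qquad E\,q(K).
\]
In \eqref{linM}, it is a combination of $(\tr p)F(K,X)$ and $E\,p(K,X)$. All these quantities vanish, which proves the claim.

By \eqref{box}, the tensors $\nabla_Kp+j\kappa p$ and $\nabla_Kq+j\kappa q$ vanish on $TH$. On semi-basic tensors, $\nabla_K$ and $\Lie_K$ agree, since $\nabla_XK=\omega(X)K$. Therefore
\[
\Lie_Kp=-j\kappa p,\qquad \Lie_Kq=-j\kappa q .
\]

\medskip
\noindent\underline{Step 3:} \emph{use of equicontinuity.}
Let $\Phi_t$ be the flow of $K$ on $H$. It preserves a Riemannian metric, so the family $(\Phi_t^*S)_{t\in\R}$ is bounded for every tensor $S$. If $\kappa\neq0$, then $\Phi_t^*p=e^{-j\kappa t}p$, so $p=0$. If $\kappa=0$, then $\Phi_t^*g^{(j)}=g^{(j)}+tp$, and again $p=0$. The same argument gives $q=0$.
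\end{proof}

\begin{proof}[Proof of Theorem \ref{reduction}(1)]
We have $\pi=O(r)$ because $\Lie_Kh=0$, and $\beta=O(r)$ because $A=O(r)$. By Lemma \ref{induction}, $\pi$ and $\beta$ vanish to infinite order along $H$. So do $\Lie_Kg=\pi$ and $\Lie_KF=d\beta$.
\end{proof}

\subsection{The analytic case}
We integrate the formal Killing field by a classical argument; compare \cite{Nom}. It does not require $K$ to be analytic.

\begin{proof}[Proof of Theorem \ref{reduction}(2)]
Suppose that $H$ is a Killing horizon, with Killing field $K$. For $X,Y$ tangent to $H$, we have $0=(\Lie_Kg)(X,Y)=-2g(K,\nabla_XY)$. So $H$ is totally geodesic. By Fact \ref{maxwell} and Theorem \ref{dynamics}(3), $\V$ is isometric.

Conversely, let $K$ be given by item (1), and let $x\in H$. For small $v\in T_xM$, let $J_v$ be the Jacobi field along $s\mapsto\exp_x(sv)$ with $J_v(0)=K(x)$ and $J_v'(0)=\nabla_vK$. The formula $K^x(\exp_xv)=J_v(1)$ defines an analytic vector field near $x$.

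The tensor
\[
(\Lie_K\nabla)(X,Y)=\nabla^2_{X,Y}K+R(K,X)Y
\]
vanishes to infinite order along $H$. So, along each geodesic from $x$, the field $K-K^x$ solves the Jacobi equation with zero initial data and with a source vanishing to infinite order at $x$. Hence $K-K^x$ vanishes to infinite order at $x$. The analytic tensors $\Lie_{K^x}g$ and $\Lie_{K^x}F$ then vanish to infinite order at $x$, so they vanish near $x$.

At the points of $H$ near $x$, the field $U=K-K^x$ satisfies $\nabla^2_{X,Y}U=-R(U,X)Y$. Along curves of $H$, this is a linear differential equation for $(U,\nabla U)$. So the $1$-jet of $U$ vanishes on $H$ near $x$. A Killing field is determined by its $1$-jet at one point. Therefore $K^y$ and $K^x$ have the same germ at $y$, for all $y\in H$ close to $x$. Since $H$ is compact, these germs glue to a Killing field on a neighborhood of $H$. It preserves $F$ and equals $K$ on $H$.
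\end{proof}

\begin{proof}[End of the proof of Theorem \ref{main}]
Let $H$ be totally geodesic. By Fact \ref{maxwell}, $\Ric_{|H}$ is basic and non-negative. By Theorem \ref{dynamics}(1), $\V$ is isometric. Both implications now follow from Theorem \ref{reduction}(2).
\end{proof}

\section{Proof of Theorem \ref{examples}, three counterexamples}\label{counter}

\subsection{A null sphere in Taub--NUT space}
Let $(\vartheta,\varphi,\psi)$ be Euler angles on $\mathbb S^3$, and set $\zeta=d\psi+\cos\vartheta\,d\varphi$. The Taub--NUT metric with parameters $m=0$ and $l=1$ is the analytic Ricci-flat metric on $\R\times\mathbb S^3$ given by
\[
g=4U\zeta^2-4\,\zeta\,dt+(1+t^2)(d\vartheta^2+\sin^2\vartheta\,d\varphi^2),\qquad U(t)=\frac{1-t^2}{1+t^2};
\]
see \cite[Section 5.8]{HE}. It is time-oriented by the null field $\partial_t$.

The function $\cos\vartheta$ is analytic on $\mathbb S^3$, being the pull-back of a height function by the Hopf map. Set $\tau=t-\cos\vartheta$ and $H=\{\tau=0\}$. This is a graph over $\mathbb S^3$. We have
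\[
g(\nabla\tau,\nabla\tau)=-U+\frac{\sin^2\vartheta}{1+t^2}=\frac{t^2-\cos^2\vartheta}{1+t^2},
\]
which vanishes on $H$. So $H$ is null, and $V=\nabla\tau$ is tangent to its generators.

The Killing field $\partial_\psi$ preserves $\tau$. It is therefore tangent to $H$ and commutes with $V$. If $H$ were totally geodesic, we would have $\Lie_Vh=0$, and $g(\partial_\psi,\partial_\psi)=4U$ would be constant along the generators. But $V(t)=-U$, so $V(U)=-UU'$, which is non-zero for $0<|t|<1$. This proves item (1).

The two Hopf circles of $H$ where $t=\pm1$ are closed generators. Every other generator spirals from one of them to the other. Taking products with flat tori gives vacuum examples in all dimensions $\geq4$.

\subsection{Carri\`ere's flow in anti-de Sitter space}
The foliation in this example is the non-isometric Riemannian flow on a hyperbolic torus bundle described in \cite{Car}. Consider on $\R^4$ the metric
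\[
g=dz^2+e^{2z}(2\,du\,dv+dx^2).
\]
This is a Poincar\'e chart of anti-de Sitter space, and $\Ric=-3g$. The matrix $C=\left(\begin{smallmatrix}5&2\\2&1\end{smallmatrix}\right)$ has eigenvalues $e^{\pm c}$, with $c>0$. So there is a lattice $\Lambda$ of the $(v,x)$-plane on which $(v,x)\mapsto(e^cv,e^{-c}x)$ acts by $C$. The map
\[
\delta(u,v,x,z)=(e^{-3c}u,\;e^cv,\;e^{-c}x,\;z+c)
\]
is an isometry which normalizes the group of translations $\Lambda$. The group $\Pi=\Lambda\rtimes\langle\delta\rangle$ acts freely and properly on $\R^4$, and preserves the time orientation. Set
\[
M=\R^4/\Pi,\qquad H=\{u=0\}/\Pi .
\]
Then $H$ is compact and null. It is totally geodesic, because the Killing field $\partial_v$ is tangent to the generators of $\{u=0\}$.

A Killing field on a connected neighborhood of $H$ lifts to a $\Pi$-invariant Killing field on a connected neighborhood of $\{u=0\}$. As the curvature is constant, this lift is an element of $\mathfrak{so}(2,3)$. The action of $\delta$ on $\mathfrak{so}(2,3)$ is diagonalizable, with the following eigenvalues:
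\begin{itemize}
\item $e^{\pm3c}$, $e^{\pm c}$, $e^{\pm c}$ on the three translations and the three special conformal fields;
\item $e^{\pm2c}$ on the null rotations $x\partial_v-u\partial_x$ and $x\partial_u-v\partial_x$;
\item $1$ on $D_1=u\partial_u+v\partial_v+x\partial_x-\partial_z$ and $D_2=v\partial_v-u\partial_u$.
\end{itemize}
So a $\delta$-invariant field has the form $s_1D_1+s_2D_2$. Its $(v,x)$-component is $(s_1+s_2)v\partial_v+s_1x\partial_x$. Invariance under $\Lambda$ forces $s_1=s_2=0$. This proves item (2).

\subsection{An electrovacuum example in dimension six}
Take the product of the previous $(\R^4,g)$ with the round sphere $\mathbb S^2$ of radius $1/3$. Let $F$ be $\sqrt6$ times the area form of this sphere. This is a solution of Freund--Rubin type \cite{FR}. Indeed, $F$ is parallel, $|F|^2=12$ and $n=5$. For $\lambda=0$, the right side of the first equation in \eqref{EM} is $-3$ times the metric on the first factor and $9$ times the metric on the second. This is the Ricci tensor of the product.

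Since $C\equiv\mathrm{Id}\pmod 2$, the projection $\Lambda\to\Lambda/2\Lambda$ extends to a homomorphism on $\Pi$ which is trivial on $\delta$. Identify $\Lambda/2\Lambda$ with the group of diagonal matrices in $\mathrm{SO}(3)$. Then $\Pi$ acts on $\R^4\times\mathbb S^2$, preserving the metric and $F$. In the quotient, $(\{u=0\}\times\mathbb S^2)/\Pi$ is a compact totally geodesic null hypersurface.

A local Killing field of the product preserves the two eigendistributions of the Ricci tensor. So, on a connected open set, it is an element of $\mathfrak{so}(2,3)\oplus\mathfrak{so}(3)$. Suppose that it is $\Pi$-invariant. Its first component vanishes by the previous paragraph. Its second component vanishes because the diagonal subgroup of $\mathrm{SO}(3)$ fixes no non-zero vector of $\mathfrak{so}(3)$. This proves item (3). \qed

\end{document}
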